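\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Nonuniqueness of Forward Self-Similar Solutions to the 2D Hypodissipative Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that forward self-similar solutions of the unforced $2$D Navier-Stokes equations with dissipation $(-\Delta)^\alpha$ are not unique, for every $\frac12<\alpha<1$. In fact their number is unbounded: for each $N$ there are $(1-2\alpha)$-homogeneous initial velocities, smooth away from the origin, with at least $N$ smooth self-similar solutions. This persists for all large amplitudes and under small symmetric perturbations of the data. The same holds for the Navier-Stokes equations with the time-dependent viscosity $t^{1/\alpha-1}$. The proof uses no computer assistance. The solutions are distinguished by the size of a small vortex dipole, which is fed by a thin jet and held in place by the strain of the surrounding flow.
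\end{abstract}

\section{Introduction}
For $\alpha\in(\frac12,1)$ and $\gamma\in\{\alpha,1\}$, we study the system
\begin{equation}\label{NS}
\pa_tu+u\cdot\nabla u+\nabla\mathsf p+t^{\frac\gamma\alpha-1}(-\Delta)^\gamma u=0,\qquad \div u=0\qquad\text{in }\R^2\times(0,\infty).
\end{equation}
The case $\gamma=\alpha$ is the hypodissipative Navier-Stokes equation. The case $\gamma=1$ is the model with time-dependent viscosity of Hou and Song \cite{HS}, which has the same scaling. Write $z=(x,y)$, with polar coordinates $(r,\theta)$, and put $\beta=\frac1{2\alpha}$. A solution is forward self-similar if $u(z,t)=t^{\beta-1}U(z/t^\beta)$. Its initial vorticity then has the form $r^{-2\alpha}g(\theta)$, and $\Omega=\operatorname{curl}U$ solves, with $\nu=1$,
\begin{equation}\label{profile}
\nu(-\Delta)^\gamma\Omega+W\cdot\nabla\Omega=\Omega,\qquad W:=U-\beta z,\qquad \Omega-r^{-2\alpha}g\in L^1(\R^2).
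\end{equation}
Hou and Song constructed a profile for $\gamma=\alpha$ and every locally Lipschitz homogeneous initial velocity, in the class $U-U_0\in H^\alpha$. Here $U_0$ is the profile of the linear equation. They raised the question of uniqueness and, for $\gamma=1$, found numerically two profiles with the same data. We show that uniqueness fails for both equations in the whole range of $\alpha$.

\subsection{Main result}
We call a function \emph{odd-odd} if it is odd in $x$ and odd in $y$.

\begin{theorem}\label{main}
Let $\alpha\in(\frac12,1)$, $\gamma\in\{\alpha,1\}$ and $N\ge2$. There exist an odd-odd $g_*\in C^\infty(\mathbb S^1)$ and $\eps_*>0$ with the following property. If $g\in C^\infty(\mathbb S^1)$ is odd-odd and
\[
\|g-g_*\|_{L^{1/\alpha}(\mathbb S^1)}\le\eps_*,\qquad \sigma\ge\eps_*^{-1},
\]
then \eqref{NS} has at least $N$ distinct self-similar solutions whose common initial velocity is the $(1-2\alpha)$-homogeneous field with vorticity $\sigma r^{-2\alpha}g(\theta)$. Their profiles are smooth and bounded, and satisfy $U-U_0\in H^1(\R^2)$.
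\end{theorem}

\noindent\textit{Remarks.} The solutions belong to the class of \cite{HS}. If $\Omega$ solves \eqref{profile} with datum $g$ and $\nu=\sigma^{-\gamma/\alpha}$, then $\Omega(z/\sigma^\beta)$ solves it with datum $\sigma g$ and $\nu=1$. We therefore fix the amplitude and take $\nu$ small. In this normalization the $N$ profiles are separated in $L^1_{loc}$ uniformly in $\nu$.

All our vorticities are odd-odd, so the mechanism is different from the symmetry breaking computed in \cite{HS} for $g=\cos k\theta$, which we do not prove. The proof does not cover $\alpha=1$, because it needs bounds for $\Omega$ in $L^p_{loc}$, $p>1$, that are uniform in $\nu$.

\subsection{Comparison with existing literature}
\subsubsection{Forward self-similar solutions}
Jia and \v Sver\'ak \cite{JS1} constructed large self-similar solutions of the $3$D Navier-Stokes equations. In $2$D, existence is due to \cite{AGKR,GLX} for $\alpha=1$ and to \cite{HS} for $\alpha\in(\frac12,1)$. Choi \cite{C1} constructed self-similar Euler flows from large data with a critical Lorentz bound on the vorticity, and obtained hypodissipative profiles as a byproduct. A Lagrangian construction of Euler profiles is given in \cite{HQSZ1}. Our Section \ref{S2} is close to these two works. Euler profiles for which $W$ has several sinks are studied in \cite{CC}.

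\subsubsection{Connection with nonuniqueness}
That one homogeneous datum should have several profiles was proposed in \cite{JS1,JS2}. It was observed numerically in \cite{GS} in $3$D, in \cite{AGKR,HS} for viscous flows in $2$D, and in \cite{BS} for the Euler equations. We know of no earlier proof for \eqref{NS}.

With a force, nonuniqueness for the $2$D hypodissipative equations was obtained from Vishik's vortex in \cite{AC}, see also \cite{MS}. Without a force, nonuniqueness of Leray-Hopf solutions in $3$D was obtained from an unstable profile by computer assistance \cite{HWY}, and by a cascade through infinitely many scales \cite{HQSZ3}. Multiscale constructions also give nonuniqueness for the $2$D Euler equations with $L^p$ vorticity \cite{C2,Co,HQSZ2}. In these works at least one of the solutions is not self-similar. Here all solutions have to solve the same stationary equation, and the only freedom is one function on the circle.

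\subsection{Strategy of the proof}
We take $g_*=-g_0+Hg_d$. The fixed part $-g_0$ drives fluid towards the origin along the $x$-axis. We have no uniqueness or stability for the flow it generates, and we need none. We only show that every inviscid limit is irrotational near the axis, and that its inflow speed $V(x)=-W_1(x,0)$ satisfies $V'>4\beta-1$ near zero and $V'<4\beta-1$ far away. The large strain comes from the logarithm in the odd-odd Biot-Savart law, as in \cite{BC,KS}.

The part $g_d$ is a thin jet along the axis, with vorticity of order $d^{-1}$ in an angle of order $d^2$. It can sustain a dipole of diameter $\ell\sim d$ that moves against the inflow. Since $\div W<0$, such a dipole is a sink, and it absorbs the fluid coming from the angles $0<\theta\lesssim\ell^2$. The balances of impulse and of circulation at its position $X$ are
\[
V'(X)=4\beta-1,\qquad \ell\approx H\int_0^{\ell^2}g_d\,d\theta .
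\]
For a staircase-shaped $g_d$ the second relation has many roots. We turn them into solutions by Leray-Schauder degree, starting from an artificial seed vortex which is then removed.

The main difficulty is that the dipole might degenerate during this homotopy, for instance into a long chain of eddies. We exclude this by a size bound for steady dipoles with $L^p$ vorticity, with no assumption on a vorticity function. Its first step is an infinitesimal form of Brock's continuous Steiner symmetrization \cite{Br}. Symmetrization was applied to steady Euler flows in \cite{GPSY,FWZ}. We also use Talenti's level set estimate \cite{T}, and averaging over closed streamlines in the manner of Prandtl and Batchelor \cite{Ba}.
\\[3pt]
\textit{Organization of the paper.} Section \ref{S2} treats the linear problem and Section \ref{S3} the background flow. Section \ref{S4} is about steady dipoles. Section \ref{S5} analyzes the jet, and Section \ref{S6} contains the degree argument. Two technical proofs are in Appendix \ref{SA}.
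\\[3pt]
\textit{Notations.} We put $\kappa=2\beta-1\in(0,1)$ and $v_*=4\beta-1$. We fix $1<p<2\beta<p_1<2$ and set $p^*=\frac{2p}{2-p}$. The first quadrant is $Q$, and $\bar z=(x,-y)$. We write
\[
I[F](z)=\int\frac{|F(z')|}{|z-z'|}\,dz',\qquad G(z,z')=\frac1{2\pi}\log\frac{|z-\bar z'|}{|z-z'|},
\]
and $GF$ for the Green potential of $F$ in the upper half-plane $\mathbb H$. We use the elementary bounds
\begin{equation}\label{green}
\frac{yy'}{\pi|z-\bar z'|^2}\le G\le\frac{y}{\pi|z-z'|},\qquad|\nabla_zG|=\frac{y'}{\pi|z-z'||z-\bar z'|},\qquad|GF|\le Cy^{2-\frac2p}\|F\|_p .
\end{equation}
For $F\ge0$, $F(E)$ means $\int_EF$. We pass to subsequences without relabeling.

\section{Preliminaries}\label{S2}
Let $\Yc$ be the space of odd-odd functions in $L^{p_1}\cap L^\infty(\R^2)$. For $\Omega\in\Yc$ the Biot-Savart velocity $U$ is bounded and log-Lipschitz, and it vanishes at infinity. With the odd-odd function $\Psi=(-\Delta)^{-1}\Omega-\beta xy$ we have $W=(\Psi_y,-\Psi_x-2\beta y)$ and $\div W=-2\beta$. Along the trajectories of $W$,
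\begin{equation}\label{area}
d\Psi=-2\beta\,y\,dx .
\end{equation}
For $\nu\in[0,1]$ let $P_\tau$ be the solution operator of $\pa_\tau+W\cdot\nabla+\nu(-\Delta)^\gamma$. It preserves positivity, and its norm on $L^m$ is at most $e^{-2\beta\tau/m}$. For $g\in C^\infty(\mathbb S^1)$ let $g^\sharp$ be $r^{-2\alpha}g$, cut off smoothly near the origin. Then
\[
F:=(W\cdot\nabla+\nu(-\Delta)^\gamma-1)g^\sharp=O((1+r)^{-1-2\alpha})
\]
is integrable. So we can define
\begin{equation}\label{S}
S_\nu[\Omega]g:=\lim_{\tau\to\infty}e^\tau P_\tau g^\sharp=g^\sharp-\int_0^\infty e^\tau P_\tau F\,d\tau ,
\end{equation}
where the integral converges in $L^1$. A fixed point $\Omega=S_\nu[\Omega]g$ solves \eqref{profile}.

\begin{lemma}[The linear problem]\label{linear}
(i) For $\nu>0$, the function $Z=S_\nu[\Omega]g$ satisfies, with $C$ independent of $\Omega$ and $\nu$,
\[
\|Z\|_{L^{2\beta,\infty}}+\nu^{\frac\alpha\gamma}\|Z\|_\infty+\nu^{-\frac{1-\alpha}\gamma}\|\nu(-\Delta)^\gamma Z\|_{\dot H^{-1}}\le C\|g\|_{L^{2\beta}} .
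\]
The bound on the first term also holds for $\nu=0$.\\
(ii) For $\nu>0$ and odd-odd $g$, the map $\Omega\mapsto S_\nu[\Omega]g$ is continuous and compact on $\Yc$. Its fixed points are smooth and satisfy $U-U_0\in H^1$.\\
(iii) Suppose that $\Omega_n\in\Yc$ converge weakly-$*$ to $\Omega$ in $L^{2\beta,\infty}$ and that $0\le\nu_n\to0$. Then $S_{\nu_n}[\Omega_n]g\to S_0[\Omega]g$ in $L^p_{loc}$, where the limit is defined by \eqref{S} with the DiPerna-Lions flow.
\end{lemma}
\begin{proof}
(i) By interpolation, $e^\tau P_\tau$ is uniformly bounded on $L^{2\beta,\infty}$. Nash's inequality gives $\|P_1\|_{L^1\to L^\infty}\le C\nu^{-1/\gamma}$ for every divergence-free $U$, and $Z=eP_1Z$. This proves the first two bounds, which imply $\|Z\|_2\le C\nu^{\frac{1-2\alpha}{2\gamma}}\|g\|_{L^{2\beta}}$. The third follows by interpolation from the energy identity $\nu\|Z\|^2_{\dot H^\gamma}=(1-\beta)\|Z\|_2^2$.

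(ii) In the physical variables, $P_1$ solves a drift-diffusion equation of order $2\gamma>1$ with bounded drift. So Duhamel's formula bounds $Z$ in a H\"older space. For $w=(1+r^2)^{a/2}$ with $0<a<2\alpha-1$ we have $W\cdot\nabla w-\nu(-\Delta)^\gamma w\le C$, and hence $\int w|Z-g^\sharp|\le C$. Both bounds are uniform on bounded subsets of $\Yc$. They give compactness, and continuity follows from uniqueness for the linear equation. At a fixed point, $U$ is one derivative better than $\Omega$, and iterating Duhamel's formula gives smoothness. Finally, $\operatorname{curl}(U-U_0)=\Omega-S_\nu[0]g$ is bounded, has mean zero and lies in $L^1(w)$. So it belongs to $L^2\cap\dot H^{-1}$.

(iii) We have $U_n\to U$ in $L^2_{loc}$, $U\in W^{1,p}_{loc}\cap(L^1+L^\infty)$, and $F_n\to F$ in $L^1$. For $\varphi\in C_c^\infty$, every weak limit of $P^n_\tau\varphi$ is a bounded solution of the limiting transport equation. By \cite{DL} this solution is unique and is given by the flow, so its $L^2$ norm is $e^{-\beta\tau}\|\varphi\|_2$. Hence the convergence is strong in $L^2$. By density and dominated convergence, \eqref{S} converges in $L^1_{loc}$, and by (i) in $L^p_{loc}$.
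\end{proof}

For $\nu=0$ and $\Omega\in\Yc$, let $z(\tau)$ be the trajectory through $z$. Then $A(z)=\lim_{\tau\to\infty}e^{-\beta\tau}z(-\tau)$ is the initial position of the particle in the physical variables. The map $A$ preserves measure, and $|A(z)-z|\le2\sup_{\tau\le0}|U(z(\tau))|$. Moreover
\begin{equation}\label{lag}
S_0[\Omega]g=g(\vartheta)\rho,\qquad\vartheta=\arg A,\qquad\rho=|A|^{-2\alpha}.
\end{equation}
If $W\cdot\nabla F=F$ on a union of trajectories issuing from a segment $\Gamma$, then, since $p<2\beta$,
\begin{equation}\label{inflow}
\|F\|_p^p\le C\int_\Gamma|F|^p|W| .
\end{equation}

The velocities are not bounded uniformly in $\nu$, but they are bounded on most lines.

\begin{lemma}[Bounds on lines]\label{lines}
Let $I^*[F](x)=\sup_yI[F](x,y)$. Then $\|I^*[F]\|_{L^{p/(2-p)}(\R)}\le C\|F\|_p$. If $F_n$ is bounded in $L^p(\mathbb H)$ and $\int y|F_n|\to0$, then $I^*[F_n]\to0$ in measure.
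\end{lemma}
\begin{proof}
H\"older's inequality in $y$ gives $I^*[F]\le C|x|^{-1/p}*\|F(x,\cdot)\|_p$, and we apply the Hardy-Littlewood-Sobolev inequality. Let $1<m<p$. For $F_n\one_{y<\eps}$ the kernel improves to $C\min(|x|^{-1/p},\eps^{1-1/p}|x|^{-1})$, which is small in $L^m$. The remaining part $F_n\one_{y>\eps}$ tends to zero in $L^m$.
\end{proof}
After a change of variables, the first estimate holds locally for any smooth foliation by curves. We also need the following result.

\begin{theorem}[{\cite[Section 4]{BKK}}]\label{BKK}
Let $\Psi\in W^{2,1}_{loc}(\R^2)$. For almost every $t$, the set $\{\Psi=t\}$ is locally a finite disjoint union of $C^1$ curves, on which $\nabla\Psi$ is continuous and nonzero.
\end{theorem}
We call a bounded function $\rho$ \emph{steady} if $\div(\rho\nabla^\perp\Psi)=0$. Testing with $\varphi F(\Psi)$ and using the coarea formula, one sees that for almost every $t$ it has a constant value $\rho(\Cc)$ on each curve $\Cc\subset\{\Psi=t\}$. If $\Cc$ is closed, $D_\Cc$ denotes its interior. When $\Psi$ is superharmonic, $\Psi>t$ in $D_\Cc$.

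\section{The background flow}\label{S3}
Let $\Ec(g,\xi)$ be the set of $L^p_{loc}$ limits of sequences $\Omega_n=S_{\nu_n}[\Omega_n]g+\xi_n$ in $\Yc$, where $\nu_n\to0$ and $\xi_n\to\xi$ in $L^{2\beta,\infty}$. By Lemma \ref{linear}, every such sequence has a convergent subsequence, and then also $S_0[\Omega_n]g\to\Omega-\xi$.

\begin{lemma}[Far field]\label{far}
For each $M$ there is $R_\infty$ with the following property. Let $\Omega\in\Ec(g,\xi)$, where $\|g\|_{L^{2,1}}+\|\xi\|_{L^{2\beta,\infty}}\le M$ and $|\xi|\le e^{-r}$ for $r\ge M$. Then in $Q\cap\{r\ge R_\infty\}$ we have $|U|\le1$ and $S_0[\Omega]k=k(\vartheta)\rho$ for all smooth $k$, with
\[
\tfrac12\le r^{2\alpha}\rho\le2,\qquad\tfrac12\le\vartheta/\theta\le2 .
\]
\end{lemma}
\begin{proof}
Constants may depend on $M$. Let $R_1$ be large. By Lemma \ref{lines} for circles and by scaling, $I[\Omega_n]\le CR_1^{1-2\alpha}$ on some circle $r=r_n\in[R_1,2R_1]$. In particular $W_n$ crosses this circle inwards. By Fatou's lemma the same bound holds for $\Omega$ on the circle $r=R_2:=\lim r_n$. The function $b=(r-2)^{-2\alpha}$ satisfies
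\[
W_n\cdot\nabla b-b\ge-Cr^{-1-2\alpha}(|U_n|-1)_+ ,
\]
and $\rho_n\le b$ near infinity. Put $E_n=|g(\vartheta_n)|(\rho_n-b)_+\one_{r>r_n}$. Integration along trajectories gives
\[
\|E_n\|_p\le C\big\|w_n(|U_n|-1)_+\big\|_{L^p(r>r_n)},\qquad w_n=|g(\vartheta_n)|\,r^{-1-2\alpha}\one_{\rho_n>b}.
\]
Since $A$ preserves measure, a dyadic sum gives $\|w_n\|_{L^2(r>R')}\le CR'^{-2\alpha}$ for $R'\ge R_1$. The functions $(|U_n|-1)_+$ are bounded in $L^{p^*}$ and converge in $L^{p^*}_{loc}$. So the weak limit $E$ of $E_n$ satisfies
\[
\|E\|_p\le CR_1^{-2\alpha}\|(|U|-1)_+\|_{L^{p^*}(r>R_2)} .
\]
For $r>R_2$ we have $|\Omega|\le|\xi|+F+E$, where $F$ is the weak limit of $|g(\vartheta_n)|\min(\rho_n,b(R_1))$. Thus $I[F]\le C\|F\|_{L^{2,1}}\le CR_1^{1-2\alpha}$. The potential $I[\Omega\one_{r<R_2}]$ decreases along rays for $r\ge R_2$, so it obeys the same bound. Hence $(|U|-1)_+\le I[E]$ for $r>R_2$, and $\|E\|_p\le CR_1^{-2\alpha}\|E\|_p$. We conclude that $E=0$.

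So for $r>R_2$ we have $|U|\le1$, the vorticity is bounded, and the backward flow is classical. This gives \eqref{lag} with $|A(z)-z|\le2$. Along a trajectory $\theta(r)$, the inward flux through the arc $(0,\theta(r))$ is $\beta r^2\theta(1+O(1/r))$, and its derivative in $r$ is $2\beta r\theta$. Therefore $\vartheta/\theta=1+O(1/r)$.
\end{proof}

\begin{proposition}[The flow near the axis]\label{back}
There are a smooth odd-odd $g_0$, vanishing near the axes, and constants $0<x_0<x_1$, $\delta>0$, $C$ such that every $\Omega\in\Ec(-g_0,0)$ vanishes for $|y|<\delta$, and $V(x):=-W_1(x,0)$ satisfies
\begin{equation}\label{V}
\beta x\le V\le\beta x+C,\qquad V'>v_*\text{ on }[0,2x_0],\qquad V'<v_*\text{ on }[x_1/2,\infty).
\end{equation}
\end{proposition}
\begin{proof}
Take $0\le g_0\le1$ on $(0,\frac\pi2)$, with $g_0=1$ on $[\theta_1,\frac\pi2-\theta_1]$. Then $R_\infty$ does not depend on $\theta_1$.

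\noindent\textbf{Step 1: Large strain.} The function $\rho$ increases along trajectories, and almost every backward trajectory leaves $B_{2R_\infty}$. So $\rho\ge c$ in $B_1$. By \eqref{lag}, $-\Omega\ge0$ in $Q$, and $-\Omega\ge c$ in $Q\cap B_1$ outside a set of measure $C\theta_1$. The Green function of $Q$ is at least $c\,xyx'y'|z'|^{-4}$ for $|z|\le|z'|$, and $\int_{Q\cap B_1}x'y'|z'|^{-4}=\infty$. Hence we can fix $\theta_1$ and $r_0>0$ such that
\begin{equation}\label{strain}
-\Psi\ge\beta xy\ \text{ in }Q,\qquad-\Psi\ge(5+\beta)xy\ \text{ in }(0,r_0)^2 .
\end{equation}

\noindent\textbf{Step 2: No vorticity near the axis.} Let $k(x)=x^{-1/2}e^{\Lambda x}$. Then $\int_0^xk\le2xk(x)$, and we fix $\Lambda$ such that $\int_0^xk\le xk(x)/4$ for $x\ge r_0$. By Fubini's theorem choose $y_0\in(r_0/2,r_0)$ and $x_*\in(R_\infty,R_\infty+1)$ with the following properties. First, $W_n\to W$ locally uniformly on the lines $y=y_0$ and $x=x_*$. Second, $W(\cdot,y_0)$ has a universal local H\"older bound. Third, $S_0[\Omega_n]g_0\to-\Omega$ in $L^p_{loc}$ on $x=x_*$. Consider
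\[
\mathcal R=\{0<x<x_*,\ 0<y<\min(y_0,\eps k(x))\}.
\]
For a small universal $\eps$, we have $\Omega=0$ on the right side of $\mathcal R$ by Lemma \ref{far}, and $W_n$ points upwards on the flat part of the top by \eqref{strain}.

We claim that, for small $\delta$ and large $n$, a backward trajectory of $W_n$ starting in $(0,x_*)\times(0,\delta)$ can leave $\mathcal R$ only through the right side. Otherwise it contains an arc $\Gamma\subset\overline{\mathcal R}\cap\{y\ge\delta\}$ running forward from a point $z^*$ on the curved top to a point $z_\delta$ of height $\delta$. Continued vertically to the axis, $\Gamma$ cuts $\mathcal R$ in two. By Green's formula, $-\int_\Gamma y\,dx$ is the area of the right piece minus $|\mathcal R\cap\{x>x^*\}|$. This is at most $\eps\int_0^{x^*}k$. So \eqref{area} and \eqref{strain} give
\[
-\Psi_n(z_\delta)\ge-\Psi_n(z^*)-2\beta\eps\int_0^{x^*}k\ge\tfrac\beta2\eps x^*k(x^*)-o(1)\ge c(\eps)>0 .
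\]
For small $\delta$ this contradicts the uniform H\"older bound on $\Psi_n$. Almost every backward trajectory does leave $\mathcal R$, so \eqref{inflow} shows that $\Omega=0$ on $(0,x_*)\times(0,\delta)$.

\noindent\textbf{Conclusion:} By Lemma \ref{far}, for $r\ge R_\infty$ the field $U$ is bounded and harmonic in a cone around the axis. So $V'=\beta+O(1/x)$, and $\beta<v_*$. By \eqref{strain}, $V'(0)>5>v_*$. Interior estimates for harmonic functions give the rest of \eqref{V}.
\end{proof}

\section{Steady dipoles}\label{S4}
In this section functions on $\mathbb H$ are extended oddly, and $s=e^{-|z|^2}$ on $\mathbb H$. Let $V>0$ and $\mu\ge0$ be constants, and let $0\le\zeta\in L^1\cap L^p(\mathbb H)$. Put
\[
\omega=\zeta+\mu s,\qquad\psi=G\omega,\qquad\Psi=\psi-Vy,\qquad T=\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2\mathrm{Id},
\]
and let $D=\{\Psi>0\}$, $K=\{\Psi\ge0\}$, both as subsets of $\mathbb H$. We call $\zeta$ a \emph{steady dipole} if
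\begin{itemize}
\item[(D1)] $\zeta=0$ almost everywhere outside $K$;
\item[(D2)] $\zeta$ is constant on each curve of almost every level set of $\Psi$;
\item[(D3)] $\mathbf f:=-\div T-\mu s\nabla\psi-V\zeta e_2$ is curl-free in $\R^2$.
\end{itemize}
The distribution $\mathbf f$ replaces $\zeta\nabla\Psi$, which need not be integrable when $p<\frac43$. Note that $\zeta=0$ almost everywhere on $\{\Psi=0\}$. By \eqref{green}, $K$ has bounded height. So $\psi$ is bounded, vanishes at infinity and has finite energy.

\begin{lemma}[Bernoulli function]\label{bern}
For a steady dipole, the function
\[
B:=\int_0^\infty\sum_{\Cc\subset\{\Psi=t\}}\zeta(\Cc)\one_{D_\Cc}\,dt\ \ge0
\]
is locally integrable. For every compactly supported Lipschitz field $\xi$ tangent to the axis,
\begin{equation}\label{mom}
\int_{\mathbb H}T:\nabla\xi+B\div\xi=\int_{\mathbb H}\mu s\,\xi\cdot\nabla\psi+V\zeta\xi_2 .
\end{equation}
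\end{lemma}
The proof is in Appendix \ref{SA}. By smooth approximation we also have
\begin{equation}\label{sym}
\int T:\nabla\xi=\frac12\iint\omega(z)\omega(z')\big(\xi(z)\cdot\nabla_z+\xi(z')\cdot\nabla_{z'}\big)G .
\end{equation}
We write $u[\omega]=\pa_yG\omega(\cdot,0)$. The semigroup property of the Poisson kernel gives
\begin{equation}\label{wall}
\int u[\omega]^2dx=\frac1\pi\iint\omega(z)\omega(z')\frac{y+y'}{|z-\bar z'|^2},\qquad\int\psi(x,y)\,dx=\int\min(y,y')\,\omega(z')\,dz'.
\end{equation}

\subsection{The shape of the cell}
\begin{lemma}[Symmetry]\label{steiner}
For a steady dipole, $B\in L^1$. There is $m\in\R$ such that every nonempty horizontal section of $K$ is an interval $[m-a(y),m+a(y)]$, with $2Va(y)\le\int\omega$. If $\mu>0$, then $m=0$.
\end{lemma}
\begin{proof}
A point $z$ with $\psi_x(z)\ne0$ is an endpoint of a maximal horizontal interval on which $\psi>\psi(z)$. We call this interval a chord, and denote by $\ell(z)$, $m(z)$, $z^\dagger$ its length, midpoint and other endpoint. Apply Lemma \ref{chord} to smooth approximations of $\zeta$. On almost every horizontal line the potentials converge in $C^1_{loc}$, and $\ell$ is lower semicontinuous under this convergence. So Fatou's lemma gives
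\[
\int\omega\,\ell\,|\psi_x|+\frac12\int_{O}\big(\psi_x(z)+\psi_x(z^\dagger)\big)^2+\big(\psi_y(z)-\psi_y(z^\dagger)\big)^2\le\int\psi_y^2-\psi_x^2 ,
\]
where $O$ is the open set on which $\Psi<0$ and $\psi_x(z)>0>\psi_x(z^\dagger)$.

Since $\int_\Cc\ell\,|dy|=2|D_\Cc|$, the coarea formula and (D2) give $\int\zeta\ell|\psi_x|=2\int B$. Thus $B\in L^1$, and \eqref{mom} extends to all Lipschitz fields tangent to the axis. For $\xi=(x,0)$ it reads $\int\psi_y^2-\psi_x^2=2\int B-2\mu\int sx\psi_x$. Hence the integral over $O$ is at most $-4\mu\int s\,m\,\psi_x$. A chord $(a,b)$ contributes $m\,(s(a,y)-s(b,y))$ to $\int s\,m\,\psi_x$, which is positive unless $m=0$. So if $\mu>0$, almost all chords are centered at zero, and $\psi$ is symmetric decreasing in $x$.

If $\mu=0$, the integral over $O$ vanishes, so $m$ is locally constant on $O$. The set $\{\Psi<0\}$ is connected by the minimum principle, and $\Psi$ is harmonic there. By analytic continuation, $\min(\Psi,0)$ is even about each value of $m$. Two different values would make it periodic in $x$, which is impossible for $\psi\not\equiv0$. Sard's theorem on each line now gives the form of the sections. The bound on $a(y)$ follows from \eqref{wall}.
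\end{proof}

\begin{lemma}[The cell is attached to the axis]\label{attach}
For a steady dipole with $K\ne\emptyset$, the set $D$ is connected, and $\Psi\ge cy$ near $(m,0)$ for some $c>0$.
\end{lemma}
\begin{proof}
We may assume $m=0$. Put $a(y)=0$ for empty sections, and let $Y$ be the height of $K$. It suffices to show that $\inf_{0<y<Y'}a(y)>0$ for all $Y'<Y$. Indeed, the interior of $K$ is then connected. If $\Psi$ vanished there, we would have $\omega=0$ and $K=\emptyset$. So the strong minimum principle and Hopf's lemma give the result.

Suppose that $y_k\to y_1\in[0,Y)$ and $a(y_k)\to0$. Then $\Psi\le0$ on the line $y=y_1$. If $y_1=0$, Fatou's lemma gives $u[\omega]\le V$. Let $B_r$ be centered at $z_1=(0,y_1)$. We may assume that
\begin{equation}\label{growth}
\zeta(B_r)\le Cr .
\end{equation}
This is clear if $y_1=0$ or if $\Psi(z_1)<0$. Once the latter case has been excluded by the argument below, we know that $\Psi\ge0$ on $\{0\}\times(0,Y)$. Comparison in half-discs then gives $\Psi\ge-C|x|$ near $z_1$, and \eqref{growth} follows from the mean value formula.

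\noindent\textbf{Step 1: There is vorticity above $y_1$.} If we regard $y$ as the radial variable in $\R^3$, then $GF/y$ is the Newtonian potential of $F/y$ in $\R\times\R^3$. Hence $Gs/y$ is strictly decreasing in $y$, and so is $G(z,z')/y$ for $y>y'$. If $\zeta$ vanished above $y_1$, we would get $\Psi<0$ there, contrary to $y_1<Y$.

\noindent\textbf{Step 2: The force on the upper part.} Each $D_\Cc$ lies on one side of the line $y=y_1$. By the relative isoperimetric inequality,
\[
|D_\Cc\cap B_r|\le C|\Cc\cap B_r|^2\le C\int_{\Cc\cap B_r}|\nabla\Psi|\int_{\Cc\cap B_r}|\nabla\Psi|^{-1}.
\]
Testing $\Delta(\Psi-t)_+$ with a cutoff bounds the first integral by $\omega(B_{2r})+C\sup_{B_{2r}\cap\mathbb H}\Psi_+=o_r(1)$. Hence $\int_{B_r}B=o(r)$.

Let $\chi_r$ vanish on $B_{r/2}$ and equal $1$ outside $B_r$, with $|\nabla\chi_r|\le C/r$. For large $k$ the field $\xi=\chi_r\one_{y>y_k}e_2$ is Lipschitz near $K$, so we can test $\mathbf f=\nabla B$ with it. Put $\zeta^+=\xi_2\zeta$ and $\phi=G(\zeta\one_{y<y_k}+\mu s)$. Symmetrizing as in \eqref{sym} and using \eqref{wall}, we get
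\begin{equation}\label{force}
V\int\zeta^+=\frac12\int u[\zeta^+]^2+\int\zeta^+\phi_y+o_r(1),
\end{equation}
uniformly in $k$. Here the terms created by $\chi_r$ in the double integral are $O(r\log\frac1r)$, by \eqref{growth} and the boundedness of $u[\zeta^+]$.

\noindent\textbf{Conclusion:} Let $b(x)$ be the balayage of $\zeta^+$ onto the line $y=y_k$. Above this line $\phi_y$ is subharmonic, and on it $\phi_y\le\phi/y_k$ by Step 1. So $\int\zeta^+\phi_y\le\int b\phi/y_k$. On and below the line, $G\zeta^+$ is the potential of $b$. Plancherel's theorem and $e^{-t}\le(1-e^{-t})/t$ therefore give $\int u[\zeta^+]^2\le\int b\,G\zeta^+/y_k$. With \eqref{force} we obtain
\[
\frac12\int u[\zeta^+]^2\le\frac1{y_k}\int b\,\Psi(\cdot,y_k)+o_r(1)\le\int_{|x|\le a(y_k)}b\,\frac{\psi(\cdot,y_k)}{y_k}+o_r(1).
\]
For fixed $r$ the last integral tends to zero, because $b$ is bounded on the interval and $\psi(\cdot,y_k)/y_k$ is bounded in $L^p_{loc}$. Letting $r\to0$ contradicts Step 1.
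\end{proof}

\subsection{The size of the cell}
\begin{proposition}\label{size}
For $0<c_1<C_1$ there is $H$ with the following property. Let $\zeta=hZ$ be a steady dipole, where $h\ge0$, $Z\ge0$ and
\[
c_1\le V\le C_1,\qquad Z\ge c_1\text{ in }D,\qquad\|Z\|_p\le C_1,\qquad\textstyle\int Z\le1 .
\]
Then $\mu\le H/3$. If $\int Z=1$, then also $h\le H/3$.
\end{proposition}
\begin{proof}
The bound on $\mu$ follows from $|D|\le1/c_1$. Suppose that $\int Z=1$ and $h\to\infty$ along a sequence. Normalize $V=1$ and $m=0$, and dilate lengths by the factor $h$. With $\Gamma=h^2$ we then have
\[
\zeta\ge c\text{ in }D,\qquad\int\zeta\sim\Gamma,\qquad\int\zeta^p\le C\Gamma,\qquad|D|\ge c\Gamma .
\]
The term $\mu s$ becomes $s_h=\mu h^{-1}s(z/h)$.

\noindent\textbf{Step 1: Local bounds.} Let $J(x,r)=\int y'\omega(z')\,(|z'-(x,0)|^2+r^2)^{-1}dz'$. By \eqref{green} there is $C_0$ such that $J(x,r)=C_0$ implies $B_r(x,0)\cap\mathbb H\subset D$. This in turn gives $J(x,r)\ge cr$. Since $J$ is continuous and decreases to zero in $r$, we conclude that $J\le C$ for $r\ge1$. Consequently
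\begin{equation}\label{loc}
\int_{B_r(x,0)\cap\mathbb H}\psi\le Cr^3\quad(r\ge1),\qquad|D\cap B_r(x,0)|\le Cr\quad(r>0),
\end{equation}
where the second bound comes from integrating $J(\cdot,1)$. Moreover, for small $\eps$,
\begin{equation}\label{atom}
\omega(B_{\eps y}(z))\le Cy/\log(1/\eps)\qquad\text{if }y\ge C_\eps .
\end{equation}
Otherwise this ball lies in $D$, and $c\eps^2y^2\le\omega(B_{y/2}(z))\le Cy$.

\noindent\textbf{Step 2: The mean height is bounded.} Use \eqref{mom} with $\xi=(0,\min(y/t,1))$. Since $\xi_2$ is concave, the kernel in \eqref{sym} is nonnegative. Let $t\to0$. By $B\ge0$, Fatou's lemma, \eqref{wall} and \eqref{loc},
\[
\frac12\int u[\omega]^2\le\int\zeta-\int\psi\,\pa_ys_h\le C\Gamma .
\]
Next, $\xi=z$ and \eqref{loc} give $\int y\zeta\le2\int B+C\Gamma$. We have $|\Cc|^2\le\omega(D_\Cc)\int_\Cc|\nabla\Psi|^{-1}$ by the Cauchy-Schwarz inequality. So
\[
\int B\le\int\zeta(z)\,\frac{|D_\Cc|\,\omega(D_\Cc)}{|\Cc|^2}\,dz,\qquad\Cc\text{ the level curve through }z .
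\]
If $y\ge C_\eps$ and $\operatorname{diam}\Cc\le\eps y$, the fraction is at most $Cy/\log(1/\eps)$ by \eqref{atom}. Otherwise put $r=y+\operatorname{diam}\Cc$. Then $|D_\Cc|/|\Cc|^2\le C_\eps/r$, by \eqref{loc} or the isoperimetric inequality. Also $\omega(D_\Cc)\le Cr\,\mathcal Mu[\omega](x')$ for $|x'-x|\le y$, where $\mathcal M$ is the maximal operator. So the fraction is bounded by $C_\eps$ times the Poisson extension of $\mathcal Mu[\omega]$. These points contribute at most $C_\eps\int u[\omega]\,\mathcal Mu[\omega]\le C_\eps\Gamma$. Taking $\eps$ small, we get $\int y\omega\le C\Gamma$.

\noindent\textbf{Step 3: A flat limit.} Let $Y(x)$ be the height of $K$ over $x$. It is nonincreasing for $x>0$. By \eqref{wall}, $a(y)\le C\Gamma$ and $xY(x)\le C\Gamma$. By Step 2, half of the area of $D$ lies at bounded height. Hence there is $c_2>0$ with $c_2\le Y\le C$ on $[c_2\Gamma,4c_2\Gamma]$. The maximal inequality gives $x_h\in[2c_2\Gamma,3c_2\Gamma]$ such that
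\[
\int_{|x-x_h|<R}\zeta^p\le CR,\qquad|Y(x_h\pm R)-Y(x_h)|\le CR/\Gamma\qquad(R\le c_2\Gamma).
\]
By \eqref{green}, $J\le C$ and Step 2, we have $|\nabla\psi|\le C/y$ for $y\ge C$ and $|x-x_h|\le c_2\Gamma/2$.

Translate $x_h$ to zero and pass to the weak limit in $W^{2,p}_{loc}$, keeping the notation. Let $l=\lim Y(x_h)>0$. Then $\psi=l$ on the line $y=l$, and so $\psi=l$ above it. In the strip $0<y<l$ the function $\Psi$ is superharmonic, bounded below and zero on the boundary. It is not identically zero, since $\Psi\in W^{2,p}_{loc}$ has slope $-1$ above the strip. Therefore $\Psi>0$ and $\zeta\ge c$ in the strip, and $\Psi=G_l\zeta$, where $G_l$ is the Green function of the strip. As $G_l$ decreases in the horizontal distance, for almost every $x$
\begin{equation}\label{pos}
\int_0^l(\Psi_y^2-\Psi_x^2)\,dy\ge2\iint_{x'<x<x''}\zeta(z')\zeta(z'')\,|\pa_{x'}G_l(z',z'')|\ge c>0 .
\end{equation}
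Indeed, for $\zeta\in C_c^\infty$ the first two expressions are equal, since both have derivative $2\int\zeta\Psi_x\,dy$. The general case follows from Fatou's lemma.

\noindent\textbf{Conclusion:} Let $\chi(x)\ge0$ be a bump function of width $R$. Before passing to the limit, apply \eqref{mom} to $(0,y\chi)$, cut off above the cell, and to $(\int_{-\infty}^x\chi,0)$. In the difference $B$ cancels, and the terms with $s_h$ tend to zero. In the limit,
\[
\int\chi(\psi_y^2-\psi_x^2)+\int y\chi'\psi_x\psi_y=\int\chi y\zeta ,
\]
with all integrals over the strip. Substituting $\psi=\Psi+y$ and $\zeta=-\Delta\Psi$ gives
\[
\int\chi(\Psi_y^2-\Psi_x^2)=-\int y\chi'\psi_x\psi_y-\int y\chi''\Psi\le CR^{\frac2p-1},
\]
by elliptic estimates on unit boxes. For large $R$ this contradicts \eqref{pos}.
\end{proof}

\section{Analysis of the thin jet}\label{S5}
Fix $H>0$ and a smooth nonincreasing $f\ge0$ on $[0,\infty)$ with compact support. For small $d$ let $g_d$ be smooth and odd-odd, with
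\begin{equation}\label{gd}
0\le g_d(\theta)\le d^{-1}f(\theta/d^2)\ \text{ on }(0,\tfrac\pi2),\quad\text{with equality for }\theta\ge d^3 .
\end{equation}
Then $g_d$ is bounded in $L^{2,1}$ and tends to zero in $L^{2\beta}$. Let $s_X$ be the odd-odd function equal to $d^{-1}e^{-|z-(X,0)|^2/d^2}$ in $Q$. For $h,\mu\in[0,H]$, $X\in[x_0,x_1]$ and a smooth odd-odd $\tilde g$, consider
\begin{equation}\label{aux}
\Omega=S_\nu[\Omega](-g_0+hg_d+\tilde g)+\mu s_X,\qquad Z:=S_\nu[\Omega]g_d .
\end{equation}
Fix also $q_*$ with $f(q_*/3)=0$. From now on $c,C$ depend only on $\alpha$, $p$ and $g_0$, while $C_*$ may also depend on $f,H,q_*$.

By Lemma \ref{linear} and compactness, there is $\nu_0(d)>0$ such that the following holds whenever $\nu+\|\tilde g\|_{L^{2\beta}}\le\nu_0(d)$. For every solution of \eqref{aux} there is $\Omega^d\in\Ec(-g_0+h'g_d,\mu's_{X'})$, with parameters in the same ranges, such that $S_\nu[\Omega]k$ and $S_0[\Omega]k$ are within $d^{20}$ of $S_0[\Omega^d]k$ in $L^p(B_{1/d})$, for $k=g_0,g_d$. Moreover $\nu$, $\|S_\nu[\Omega]\tilde g\|_{L^{2\beta,\infty}}$ and the $\dot H^{-1}$ norm of the viscous term are at most $d^{20}$. A sequence of such solutions with $d\to0$ is called \emph{admissible}, and all limits below refer to one. We may assume that $h,\mu,X$ converge to $h_\infty,\mu_\infty,X_\infty$, and that $\Omega\to\Omega^0\in\Ec(-g_0,0)$. Let $\Psi^0,W^0,V$ belong to $\Omega^0$.

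\subsection{Localization}
Fix $x_2>2x_1$ beyond the radius $R_\infty$ given by Lemma \ref{far} for all $\Omega^d$. We work in
\[
\Pi=\{x_-<x<x_+,\ 0<y<\delta'e^{\Lambda x}\},
\]
where $x_-\in(\frac{x_0}4,\frac{x_0}2)$, $x_+\in(x_2,x_2+1)$ and $\delta'\in(\delta_1,2\delta_1)$. Fix $\Lambda$ large and then $\delta_1$ small, independently of the sequence. Then $\Omega^0=0$ near $\Pi$, $S_0[\Omega^d]g_0=0$ on the right side, and $W^0$ points strictly outwards on the top and on the left side. By Lemma \ref{lines} we can choose $x_\pm,\delta'$, depending on $d$, such that $I[\Omega-\Omega^0]\to0$ uniformly on these three sides. We can also arrange that the traces of $S_0[\Omega]k$ and $S_0[\Omega^d]k$ on the right side differ by at most $d^{15}$ in $L^p$. Then $W$ enters $\Pi$ only through the right side. By the maximum principle,
\begin{equation}\label{split}
\Psi=G(\Omega\one_\Pi)+\Psi^\flat,\qquad\Delta\Psi^\flat=0,\qquad\nabla\Psi^\flat\to\nabla\Psi^0\ \text{ uniformly in }\Pi .
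\end{equation}
Let $\hat Z$ solve $W\cdot\nabla\hat Z=\hat Z$ in $\Pi$ with inflow values $S_0[\Omega^d]g_d$. By \eqref{inflow},
\begin{equation}\label{err}
\Omega=h\hat Z+\mu s_X+e,\qquad\|e\|_{L^p(\Pi)}+\|Z-\hat Z\|_{L^p(\Pi)}\le d^{10}.
\end{equation}
A trajectory entering at height $y$ gets the \emph{label} $q=y/(x_+d^2)$. Its \emph{age} $\tau$ is the time along it, starting from $-2\alpha\log x_+$ at entry. By Lemma \ref{far},
\begin{equation}\label{coord}
dz\sim d^2e^{-2\beta\tau}\,dq\,d\tau,\qquad\frac{e^\tau}{3d}f(3q)\one_{q\ge3d}\le\hat Z\le\frac{3e^\tau}{d}f(q/3),
\end{equation}
with universal constants in the first relation. The \emph{jet} is the set $\{q\le q_*\}$. It has area at most $C_*d^2$, and
\[
\|\hat Z\|_1+\|\Omega\one_\Pi\|_1\le C_*d,\qquad\|\hat Z\|_p+\|\Omega\one_\Pi\|_p\le C_*d^{\frac2p-1}.
\]

Put $\eps_0=\beta x_0/100$. We call the vertical line at $x$ \emph{regular} if $I^*[\Omega\one_\Pi](x)\le4\eps_0$, and a \emph{gate} if $I^*[\Omega\one_\Pi](x)\le\eps_0$. Both $x_\pm$ are gates. By Lemma \ref{lines}, the lines that are not gates form an open set of measure at most $C_*d$. On a regular line, $|W_1+V|\le5\eps_0\le V/5$ for $y\le\sqrt d$. So at these heights it can be crossed only leftwards.

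\begin{lemma}[Confinement]\label{conf}
The jet lies in $\{y\le C_*d\}$, and it crosses regular lines at heights at most $C_*d^2$. In $\{x\le2x_1\}$ its age is at least $-C$. There is a universal $\tau_0$ such that a trajectory of the jet which reaches the age $\tau_0$ in $\Pi$ has by then spent time at least $1$ on irregular lines.
\end{lemma}
\begin{proof}
Follow a trajectory of the jet while $y\le\sqrt d$. When it crosses a regular line, $-\int y\,dx$ is the area beneath it. By \eqref{area}, $-\Psi$ is then at most its value at entry, and so $y\le C_*d^2$.

Suppose that it reaches a record height $y^*$ at $z^*$, over a maximal irregular interval $(a,b)$. The arc since its entry at $x=b$ cuts the rectangle $(a,b)\times(0,y^*)$ in two, so $|\int y\,dx|\le(b-a)y^*$. Thus $-\Psi(z^*)\le C_*d^2+o(1)y^*$. Suppose that $|\Omega|\one_\Pi\le F_1+F_2$ with $I^*[F_1](x^*)\le3\eps_0$. Then \eqref{split} and \eqref{green} give
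\begin{equation}\label{height}
y^*\le C_*\big(d^2+\|F_2\|_p^{p/(2-p)}\big).
\end{equation}
The choice $F_1=0$ gives $y^*\le C_*d$. Finally, by \eqref{V}, the time spent on regular lines is at most $2\alpha\log x_++C$. It is at least $2\alpha\log x_+-C$ once the trajectory has reached $x=2x_1$.
\end{proof}

\subsection{Two barriers}
The first barrier prevents new dipoles from forming upstream of the seed.

\begin{lemma}[Gap]\label{gap}
There are $\eta,R_0>0$, independent of the sequence, with the following property. Let $b\ge X+R_0d$ be a gate with $h\int_{x>b}y\hat Z\le2\eta d^2$. Then the part of the jet in $\{x>b\}$ with $\tau>\tau_0$ has area $o(d^2)$, and $\int_{x>b}y\hat Z=o(d^2)$.
\end{lemma}
\begin{proof}
Let $md^2$ be the area of the part of the jet on irregular lines $x>b$. Let $E$ be the part of the jet in $\{x>b\}$ where $\tau>\tau_0$ or $y>C_*d^2$. By Lemma \ref{conf} and \eqref{coord}, the labels that reach the age $\tau_0$ in $\{x>b\}$ have measure at most $Cm$. Hence
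\[
|E|\le C_*md^2,\qquad\|\hat Z\one_E\|_p^p\le C_*m\,d^{2-p}.
\]
Put $F_2=h\hat Z\one_E+|e|$ and $F_1=|\Omega|\one_{x<b}+(\mu s_X+h\hat Z\one_{E^c})\one_{x>b}$, both restricted to $\Pi$. For $x>b$, each of the three terms of $F_1$ has potential at most $\eps_0$. For the first this holds because $b$ is a gate, and for the second because $R_0$ is large. The third has potential $O(d\log\frac1d)$. By Lemma \ref{lines}, the irregular lines $x>b$ have measure at most $C\|F_2\|_p^{p/(2-p)}$. Together with \eqref{height} this gives
\[
m\le C_*m^{\frac2{2-p}}+o(1).
\]
By the second part of Lemma \ref{lines}, applied at the scale $d$, $\limsup m$ is as small as we like if $\eta$ is small. Therefore $m\to0$, and both claims follow.
\end{proof}

The second barrier fixes the position. Define
\[
\Xc=\int_Qs_X\,(W_2-\kappa y).
\]

\begin{lemma}[Impulse balance]\label{position}
If $h=0$, then $\Xc=(V'(X)-v_*+o(1))\int_Qys_X$. For general $h$, if $\Xc=0$ and $V'(X_\infty)\ne v_*$, then $\int y(h\hat Z+\mu s_X)=o(d^2)$ over a fixed neighborhood of $(X_\infty,0)$ in $\mathbb H$.
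\end{lemma}
\begin{proof}
By \eqref{split}, near $(X_\infty,0)$ we have
\[
W_2-\kappa y=-\pa_xG(\Omega\one_\Pi)+\big(V'(x)-v_*+o(1)+O(y)\big)y .
\]
The first claim follows, since $\pa_xG$ is antisymmetric. For the second put $\omega=h\hat Z+\mu s_X$ and
\[
\mathcal F(x)=\iint_{x'<x<x''}\omega(z')\omega(z'')\,|\pa_{x'}G(z',z'')| .
\]
Outside a set of $x$ of measure $O(d^{0.1})$, the mass of $\omega$ within horizontal distance $r$ is at most $d^{0.9}r$ for all $r$. On the jet, $|\pa_xG|\le C_*\min(r^{-1},d^2r^{-3})$ at horizontal distance $r$. So $\mathcal F(x)=o(d^2)$ for these $x$.

Let $\Theta=\phi(x)\chi(y)$ be a uniformly Lipschitz cutoff, equal to $1$ near $(X_\infty,0)$ and supported where $V'-v_*$ has a strict sign. We can choose $\phi'$ supported on regular lines with $\mathcal F=o(d^2)$. We can choose $\chi'$ supported on horizontal lines $y\in(\delta_1/2,\delta_1)$ on which $|W|\le C_*$. Test the equation of $\Omega-\mu s_X$ with $y\Theta$, and add $\mu\Xc=0$. The terms with $\nabla\Theta$ are $O(d^3)$ by Lemma \ref{conf} and \eqref{err}. So
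\[
\int\Theta\,\Omega\,(W_2-\kappa y)=O(d^3).
\]
After symmetrization, $\int\Theta\Omega\,\pa_xG(\Omega\one_\Pi)$ has a bounded kernel. We may therefore drop $e$, and this term is at most $\int|\phi'|\mathcal F+O(d^3)$ in absolute value. Hence $\int\Theta\,(V'-v_*)\,y\omega=o(d^2)$.
\end{proof}

\subsection{The limit at the scale of the dipole}
Let $Z_\infty$ be the weak $L^p$ limit of $d\,\hat Z(X+dx,dy)$. By \eqref{split} and \eqref{err}, the functions $d^{-1}\Psi(X+dx,dy)$ converge weakly in $W^{2,p}_{loc}$ to
\[
\Psi_\infty=G(h_\infty Z_\infty+\mu_\infty s)-V(X_\infty)y .
\]
We use the notation $D,K$ of Section \ref{S4} for $\Psi_\infty$.

\begin{lemma}\label{blow}
The function $h_\infty Z_\infty$ is a steady dipole, and $Z_\infty=0$ outside $K$. If $h=0$ or $\Xc=0$ along the sequence, then $K\subset B_{R/2}$ for a constant $R\ge R_0$ independent of the sequence.
\end{lemma}
\begin{proof}
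Test the equation with $\varphi((z-(X,0))/d)$. The linear terms in $\Omega$ other than transport are $O(d)$, and the rescaled velocities converge strongly in $L^2_{loc}$. This gives (D3). In the same way the weak limits of the truncations $\min(d\hat Z,k)$ are steady. They increase to $Z_\infty$, which gives (D2).

Choose two gates whose rescaled positions converge to $a<b$. They can be taken arbitrarily far to the left and right. Let $q\le q_*$, and let $\rho$ be the weak limit of the rescaled indicator of the fluid between the gates with label at most $q$. Its flux through the gates is $O(d^2)$, so $\rho$ is steady. It is compactly supported, so it vanishes on the level curves that are not closed. Test the equation of the indicator with $F(\Psi/d)$, where $F\in C^1$ and $F(0)=0$. On the gates $\Psi=O(d^2)$ in the jet. So \eqref{area} gives in the limit
\begin{equation}\label{PB}
\int\rho F(\Psi_\infty)=-\int\rho F'(\Psi_\infty)\,y\,\pa_y\Psi_\infty=\int F'(t)\sum_{\Cc\subset\{\Psi_\infty=t\}}\rho(\Cc)|D_\Cc|\,dt .
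\end{equation}
Take $F$ increasing on $(-\infty,0)$ and zero on $[0,\infty)$. The two sides have opposite signs, so $\rho=0$ outside $K$. For $q=q_*$ this proves that $Z_\infty=0$ outside $K$.

By \eqref{green} and Lemma \ref{steiner}, $K$ has height and width at most $C_*$, and it is centered at zero if $\mu_\infty>0$. If $\mu_\infty=0$ and $K\ne\emptyset$, then $h_\infty>0$, and $\Xc=0$ gives $\int Z_\infty\pa_xGs=0$. Since $x\,\pa_xGs<0$ for $x\neq0$, the set $K$ meets the line $x=0$.
\end{proof}

With this $R$, define the mass near the seed and the upstream impulse by
\[
\Nc=\frac1d\int_{Q\cap B_{Rd}(X,0)}Z,\qquad\Sigma=\frac h{d^2}\int_{X+Rd}^{x_2}\int_0^{\delta_1}yZ\,dy\,dx .
\]

\begin{proposition}[What the dipole absorbs]\label{fill}
Suppose that $\Sigma\le\eta$, and that $h=0$ or $\Xc=0$, along an admissible sequence. Then $\Sigma\to0$ and $\Nc\to\int Z_\infty$. For every $q\in(0,q_*]$, at least one of the following holds:
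\begin{itemize}
\item[(a)] $|K|\ge cq$ and $\int Z_\infty\ge cqf(3q)$;
\item[(b)] $Z_\infty\ge cf(3q)$ in $D$, and $\int_DZ_\infty^m\le C\int_0^qf^m$ for $m=1$ and $m=p$.
\end{itemize}
\end{proposition}
\begin{proof}
Take the gates in the previous proof with $a<-R$ and $b>R$. By Lemma \ref{far}, $\int_{x>x_2}y\hat Z=O(d^3)$. So Lemma \ref{gap} applies at the right gate. Together with Lemma \ref{blow} it gives the two limits.

Suppose that, along a subsequence, no trajectory with label at most $q$ crosses the left gate. By \eqref{coord}, the fluid with these labels and with age in $(\tau_0,\tau_0+1)$ has area at least $cqd^2$. By Lemma \ref{gap}, all of it but an area $o(d^2)$ lies between the gates. Since $\rho=0$ outside $K$, we obtain (a).

Otherwise let $\Gamma$ be such a trajectory. Almost every point beneath $\Gamma$ has label at most $q$. We may assume $D\ne\emptyset$. The rescaled velocities converge locally uniformly on almost every vertical line. By Lemma \ref{attach}, there is a set of $x$ of positive measure with vertical segments $\{x\}\times[0,y_x]$ on which $\pa_y\Psi_\infty>0$. On each such segment $W_1>0$ for small $d$. But the lowest intersection of $\Gamma$ with a vertical line cannot be a rightward crossing. So these segments lie beneath $\Gamma$, and $\rho=1$ almost everywhere on their union.

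Hence $\rho(\Cc_t)=1$ for almost all small $t$, where $\Cc_t$ is the curve of level $t$ that meets these segments. Since $D$ is connected, the sets $D_{\Cc_t}$ exhaust $D$ as $t\to0$. By \eqref{PB}, $\int_{\Psi_\infty>t}\rho\ge|D_{\Cc_t}|$. So $\rho=1$ in $D$. Now (b) follows from \eqref{coord} and the bound $\tau\ge-C$.
\end{proof}

\section{Existence of many profiles}\label{S6}
Let $f_0$ be smooth and nonincreasing, with $f_0=1$ on $[0,3]$ and $f_0=0$ on $[4,\infty)$. For a finite set $J\subset\mathbb Z$ containing $0$, put
\[
f(q)=\sum_{i\in J}\lambda^{-i}f_0\Big(\frac q{L\lambda^{2i}}\Big).
\]
Uniformly in $J$ and in $\lambda\in(0,\frac12]$,
\begin{equation}\label{f}
f(3L)\ge1,\qquad\|f\|_{L^p(0,L)}\le CL^{1/p},\qquad\int_0^qf\le2q+8L\lambda .
\end{equation}

\begin{proposition}\label{exist}
There are $L,H,\lambda$, independent of $J$, with the following property. If $d$ is small and $\nu+\|\tilde g\|_{L^{2\beta}}\le\nu_0(d)$, then \eqref{aux} has a solution with
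\[
h=H,\qquad\mu=0,\qquad\Xc=0,\qquad\Sigma\le\eta,\qquad\sqrt\lambda\le\Nc\le1 .
\]
\end{proposition}
\begin{proof}
Choose $L$ with $cL>1$, where $c$ is the constant in Proposition \ref{fill}. If $\int Z_\infty\le1$, alternative (a) then fails for $q=L$. So by (b) and \eqref{f}, Proposition \ref{size} applies with constants independent of $J$, $\lambda$ and $H$. This determines $H$. We choose $\lambda$ in Step 1, and we take $q_*\ge L$.

For parameters $t\in[0,1]$ and $n\in[\sqrt\lambda,1]$, consider the system
\begin{equation}\label{sys}
\eqref{aux}\text{ with }h=tm,\ \mu=(1-t)m,\qquad\Xc=0,\qquad\Nc=n
\end{equation}
for the unknown $(\Omega,X,m)$ in the set
\[
\mathcal O_t=\{\|\Omega\|_\Yc<M,\ x_0<X<x_1,\ 0<m<H,\ \Sigma<\eta\}.
\]
Here $M$ exceeds the bound that Lemma \ref{linear}(i) gives for the right side of \eqref{aux}. By Lemma \ref{linear}(ii), the system is a compact perturbation of the identity. Each claim in Steps 1 and 2 holds for small $d$, since otherwise there would be an admissible sequence of counterexamples.

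\noindent\textbf{Step 1: A priori estimates.} Consider solutions of \eqref{sys} with $X\in[x_0,x_1]$, $m\in[0,H]$ and $\Sigma\le\eta$. By Proposition \ref{fill} we have $\Sigma<\eta$ and $\int Z_\infty>0$. Hence $K\ne\emptyset$ and $h_\infty Z_\infty+\mu_\infty s\ne0$. This excludes $m=0$. By Lemma \ref{position} and \eqref{V}, it also excludes $X=x_0$ and $X=x_1$. If $n=1$, Proposition \ref{size} excludes $m=H$.

If $t=1$ and $n=\sqrt\lambda$, there is no solution at all. Indeed, by \eqref{green} and the weak $L^2$ bound for $I$, we have $|K|\le CH^2\lambda$. So (a) fails for some $q\le CH^2\lambda$. Since $h_\infty>0$, the function $Z_\infty$ vanishes outside $D$. Then (b) and \eqref{f} give
\[
\sqrt\lambda=\int_DZ_\infty\le C(H^2+L)\lambda ,
\]
which is false for small $\lambda$.

\noindent\textbf{Step 2: The degree at $t=0$, $n=1$.} Here $h=0$ and $\Sigma=0$. Consider any solution of \eqref{aux}. By Lemma \ref{position}, $\Xc>0$ if $X=x_0$, and $\Xc<0$ if $X=x_1$. If $m=0$, then $K=\emptyset$, and so $\Nc<1$. If $m=H$, then $\Nc>1$ by the bound on $\mu$ in Proposition \ref{size}. We can therefore deform $(\Xc,\Nc-1)$ linearly to $(\frac{x_0+x_1}2-X,\,m-\frac H2)$. Then we deform the right side of \eqref{aux} to zero. The degree is $\pm1$.

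\noindent\textbf{Conclusion:} Increase $t$ to $1$, keeping $n=1$. By Step 1 the degree stays $\pm1$. Now decrease $n$ to $\sqrt\lambda$, where there is no solution. For some $n$ a solution must lie on $\pa\mathcal O_1$, and by Step 1 it has $m=H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d_j=\lambda^jd$ for $1\le j\le N$. Let $k_d$ be the odd-odd function given on $(0,\frac\pi2)$ by
\[
\sum_{j=1}^Nd_j^{-1}f_0\Big(\frac\theta{Ld_j^2}\Big),
\]
cut off smoothly in $\{\theta<d_N^3\}$. For each $j$ it satisfies \eqref{gd}, with $d_j$ in place of $d$ and with $J=\{1-j,\dots,N-j\}$. Set $g_*=-g_0+Hk_d$. Let $d$ be small, and let $\nu$ and $\tilde g=g-g_*$ be small depending on $d$. Proposition \ref{exist} gives solutions $\Omega^j=S_\nu[\Omega^j]g$, with positions $X_j$.

We claim that $\|\Omega^j-\Omega^i\|_{L^1(B_{2x_1})}\ge d^2$ for $i\ne j$, if $d$ is small. Suppose that this fails along a sequence, with $X_j\ge X_i$, say. Blown up at $X_j$ at the scale $d$, the profile $\Omega^j$ converges weakly to a compactly supported nonnegative function on $\mathbb H$ with mass in $[H\lambda^{j+1/2},H\lambda^j]$. The profile $\Omega^i$, blown up at the same point, has the same limit. If $(X_j-X_i)/d$ stays bounded, this mass also lies in $[H\lambda^{i+1/2},H\lambda^i]$, which is impossible. If $(X_j-X_i)/d\to\infty$, then the upstream impulse $\Sigma$ of $\Omega^i$ does not tend to zero, contrary to Proposition \ref{fill}.

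Now fix $d$. By Lemma \ref{linear}(ii), the $N$ profiles are smooth and bounded and satisfy $U-U_0\in H^1$. The rescaling described after Theorem \ref{main} completes the proof.
\end{proof}

\appendix
\section{Appendix: Proofs of two technical lemmas}\label{SA}
\begin{proof}[Proof of Lemma \ref{bern}]
By (D3), $\mathbf f=\nabla\tilde B$, where $\tilde B$ is even in $y$ and zero for large $|y|$. Since $T\in L^{p^*/2}_{loc}$ and $p^*>2$, we have $\tilde B\in L^1_{loc}$. Mollify at the scale $\eps$. In $\mathbb H$,
\[
\pa_y\tilde B_\eps=\omega_\eps\pa_y\psi_\eps-(\mu s\psi_y+V\zeta)_\eps+r_\eps,\qquad|r_\eps(z)|\le C\eps\Big(\eps^{-2}\int_{B_\eps(z)}|\nabla^2\psi|\Big)^2 ,
\]
by the Sobolev-Poincar\'e inequality applied to the commutator in $T$. For almost every $x$, the integral of $|\nabla^2\psi|^p$ over $\{|x'-x|<\eps\}$ is $O(\eps)$. On such a line the expression in brackets is $O(\eps^{-1/p})$ and is bounded in $L^1_{loc}(dy)$. So $r_\eps\to0$ in $L^1_{loc}(dy)$. Hence $\pa_y\tilde B=\zeta\Psi_y$ on almost every vertical line, where $\Psi_y$ is locally bounded.

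Let $B_k$ be defined like $B$, with $\min(\zeta,k)$ in place of $\zeta$. The coarea formula gives $\nabla B_k=\min(\zeta,k)\nabla\Psi$. Integrating along vertical lines and letting $k\to\infty$, we find $B=\tilde B$ almost everywhere. Now \eqref{mom} is the identity $\mathbf f=\nabla B$, tested with the reflected field $\xi$.
\end{proof}

\begin{lemma}[Chord inequality]\label{chord}
Let $\psi=G\omega$, where $\omega\ge0$ is smooth on $\overline{\mathbb H}$ and rapidly decreasing. With $\ell$ and $z^\dagger$ as in the proof of Lemma \ref{steiner},
\[
\int\omega\,\ell\,|\psi_x|+\frac12\int_{\psi_x>0}\big(\psi_x(z)+\psi_x(z^\dagger)\big)^2+\big(\psi_y(z)-\psi_y(z^\dagger)\big)^2\le\int\psi_y^2-\psi_x^2 .
\]
\end{lemma}
\begin{proof}
On $\{a<b,\ y>0\}\subset\R^3$ put $M(a,b,y)=\min_{a\le x\le b}\psi(x,y)$, and let $\mathbf e=(1,-1,0)$. The function $M$ is semiconcave, so the singular part of $-\Delta M$ is nonnegative. Also $\pa_{\mathbf e}M\ge0$. The chain rule in $BV$ gives the Rellich identity
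\[
\div\big(\pa_{\mathbf e}M\,\nabla M-\tfrac12|\nabla M|^2\mathbf e\big)=\overline{\pa_{\mathbf e}M}\,\Delta M ,
\]
where the bar denotes the mean of the two traces on the jump set. There is no flux through $y=0$, and none at infinity, where $|\nabla M|$ decays quadratically. On $a=b$ the gradient of $M$ is $(\psi_x,0,\psi_y)$ or $(0,\psi_x,\psi_y)$. Therefore
\[
\int\overline{\pa_{\mathbf e}M}\,d(-\Delta M)=\int\psi_y^2 .
\]
Almost everywhere on the set where the minimum is attained inside $(a,b)$, we have $\pa_{\mathbf e}M=0$. Where it is attained only at an endpoint, the integrand is the value of $\omega|\psi_x|$ at that endpoint. So the absolutely continuous part contributes $\int\omega\ell|\psi_x|$.

Near a chord $(a,b)$ with $A=\psi_x(a,y)>0$ and $A'=-\psi_x(b,y)>0$, we have $M=\min(\psi(a,y),\psi(b,y))$. Put $E=\psi_y(a,y)-\psi_y(b,y)$. The jump of $\nabla M$ on the surface formed by these chords contributes
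\[
\int\frac{(A+A')(A^2+A'^2+E^2)}{2A'}\,da\,dy\ge\int A(A+A')\,da\,dy+\frac12\int\big((A-A')^2+E^2\big)\,da\,dy .
\]
By the coarea formula on each line, $\int A(A+A')\,da\,dy=\int\psi_x^2$. The rest of the singular part is nonnegative.
\end{proof}

\end{document}
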